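\documentclass[10pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\bs}{\bar{s}}
\newcommand{\bt}{\bar{t}}
\newcommand{\be}{\bar{\eta}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\tF}{\widetilde{\mathcal{F}}}

\begin{document}

\title{Functorial flattening of morphisms of finite type}
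\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every morphism of finite type $X\to S$ of Noetherian schemes, and every
coherent sheaf $\FF$ on $X$, we attach a finite sequence of blowings-up of $S$
which makes the strict transform of $\FF$ flat and commutes with all flat base
changes. This is a functorial form of the flattening theorem of Raynaud and
Gruson, previously available for proper morphisms. The centres are built from
local flatteners, whose variation from point to point is controlled by
induction on the fibre-dimension.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

We prove that the flattening theorem of Raynaud and Gruson can be made
functorial. Given a morphism of finite type $f:X\to S$ of Noetherian schemes and
a coherent $\OO_X$-module $\FF$, we construct a flattening sequence of
blowings-up of $S$ whose formation commutes with every flat base change. The
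morphism need not be proper or even separated, and there is no condition on the
characteristic or on the singularities of $S$.

When $X=S$, linear algebra suffices. If the fibre of $\FF$ at $s$ has dimension
$q$, then the Fitting ideal $\mathrm{Fitt}_{q-1}(\FF)$ is the \emph{local
flattener} at $s$; i.e., the smallest ideal modulo which $\FF_s$ becomes flat.
At a nearby point, the same ideal is either the unit ideal or again the local
flattener. So the flatteners come from finitely many global ideals, and these
provide canonical centres.

For projective $f$, a canonical flattening is obtained by taking a closure in
the Quot scheme. Raynaud and Gruson \cite[5.2.2]{RG} proved that a flattening
blowing-up exists for every morphism of finite type, but their construction
depends on choices. In analytic geometry, Hironaka \cite{H} flattened proper
morphisms by blowing up flatteners; see \cite{HLT} for the local theory.
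Rydh \cite{Ry} gave a functorial algorithm for proper algebraic morphisms, with
smooth centres in characteristic zero. To our knowledge, the existence of a
functorial procedure without properness, i.e., in the generality of \cite{RG}
over a Noetherian base, has remained open.

The difficulty is that, without properness, the flatteners along the fibres of
$f$ do not define subschemes of $S$. For example, let $S$ be an irreducible nodal
curve, let $X$ be its normalization with one point over the node removed, and
let $\FF=\OO_X$. The flattener over the node is the ideal of one branch, which
does not exist in the Zariski topology. Or let $S=\Spec k[u,v]$, with origin
$o$, let $X=S\sqcup(S\setminus\{o\})$, and let $\FF$ be $\OO/(v^2)$ on the first
piece and $\OO/(v)$ on the second. The flattener along the fibre over $o$ is
$(v^2)$, while over every other point of the line $v=0$ it is $(v)$.

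Our starting point is the inductive criterion for flatness of Adamus, Bierstone
and Milman \cite{ABM}. It splits flatness into the vanishing of an ideal of
coefficients and the flatness of a module of smaller fibre-dimension. (Its
algebraic counterpart belongs to the d\'evissage of \cite{RG}.) In \cite{ABM},
the criterion is used to construct the local flattener and to prove an inclusion
between the flatteners at nearby points. We use the same induction to obtain an
equality: at a more general point of $S$, a local flattener becomes either the
unit ideal or a \emph{sum} of local flatteners. The set of all such sums is
finite, and it is intrinsic at each point of $S$. Because these sets are stable
under generization, all their members can be principalized canonically,
working from general points towards special ones. An observation of Hironaka
then shows that every fibre along which flatness still fails has become
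strictly smaller.
\medskip

\emph{Statement of the flattening theorem.} For an $S$-scheme $T$, we write $X_T$
and $\FF_T$ for the pull-backs of $X$ and $\FF$. If $T\to S$ is the blowing-up
with centre $C$, then the \emph{strict transform} of $\FF$ is the quotient of
$\FF_T$ by the sections supported over $C$. For a sequence of blowings-up, the
strict transform is defined step by step. A blowing-up is \emph{empty} if its
centre is empty. (The blowing-up of a Cartier divisor does not change $S$, but
it may change $\FF$.)

\begin{theorem}
\label{thm:main}
To every morphism of finite type $X\to S$ of Noetherian schemes and every
coherent $\OO_X$-module $\FF$, one can associate a finite sequence of non-empty
blowings-up
\[
S_n\to\dots\to S_1\to S_0=S
\]
with the following properties.
\begin{enumerate}
\item Every centre lies over $S\setminus U$, where $U$ is the largest open
subset of $S$ over which $\FF$ is flat.
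\item The strict transform of $\FF$ is flat over $S_n$.
\item If $S'\to S$ is a flat morphism of Noetherian schemes, then the sequence
associated to $\FF_{S'}$ is the pull-back of the sequence associated to $\FF$,
with the empty blowings-up omitted.
\item The sequence does not change if $\FF$ is replaced by $h^*\FF$, where
$h:X'\to X$ is faithfully flat and of finite type, or by $i_*\FF$, where $i$ is a
closed immersion of $X$ into an $S$-scheme of finite type.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. The proof does not
use the flattening theorem of \cite{RG}.

\begin{remark}
\label{rem:index}
The construction consists of \emph{rounds}, each made of \emph{steps}. If we
continue every round, and the sequence of rounds, by empty blowings-up, then the
centres are indexed by pairs of natural numbers, and all but finitely many are
empty. We will show that the centre with a given index commutes with flat base
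change and is unaffected by the operations in (4).
\end{remark}

\section{Applications: stacks, group actions, smooth centres}
\label{sec:applications}

All algebraic stacks below are quasi-separated.

\begin{theorem}[Flattening of algebraic stacks]
\label{thm:stacks}
Theorem~\ref{thm:main} holds for morphisms of finite type of Noetherian
algebraic stacks. If $S$ is only locally Noetherian, then the modifications of
its quasi-compact open substacks glue to a proper representable morphism
$\tS\to S$, which is an isomorphism over $U$ and makes the strict transform of
$\FF$ flat.
\end{theorem}

\begin{remark}
The morphism $X\to S$ need not be representable, and the stabilizers are
arbitrary. A non-functorial flattening theorem for stacks was announced by Rydh
\cite{Ry2}. The gluing in the second assertion depends on functoriality.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:stacks}]
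Suppose first that $S$ is a scheme. Choose a smooth surjection $X'\to X$ from an
affine scheme, and use the sequence associated to the pull-back of $\FF$. Any two
choices are dominated by a third, so the result is independent of $X'$, by
Theorem~\ref{thm:main}(4). In general, choose smooth surjections $S'\to S$ and
$S''\to S'\times_SS'$ from affine schemes. By Remark~\ref{rem:index}, the two
pull-backs to $S''$ of each centre over $S'$ coincide. The centres therefore
descend, one after another. All the assertions of Theorem~\ref{thm:main} can be
checked on smooth covers. The last statement follows from (3), applied to open
immersions.
\end{proof}

\begin{corollary}[Equivariant flattening]
Let $G$ be a flat group scheme of finite type over a Noetherian scheme $\Lambda$.
Suppose that $X\to S$ is a $G$-equivariant morphism over $\Lambda$ and that $\FF$
is $G$-equivariant. Then all the centres in Theorem~\ref{thm:main} are
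$G$-invariant. The same holds for an arbitrary abstract group of automorphisms
of $(X\to S,\FF)$.
\end{corollary}

\begin{proof}
Apply Remark~\ref{rem:index} to the action and to the projection
$G\times_\Lambda S\to S$, both of which are flat. In the second case, apply it to
each automorphism of $S$.
\end{proof}

\begin{corollary}[Smooth centres]
Suppose that $S$ is a smooth variety over a field of characteristic zero. Then
there is a sequence of blowings-up $T\to S$ with smooth centres lying over
$S\setminus U$, functorial with respect to smooth morphisms of such varieties, such
that the quotient of $\FF_T$ by the sections supported over $S\setminus U$ is flat
over $T$.
\end{corollary}

\begin{proof}
The open set $U$ is dense, by generic flatness. Put $T_0=S$. Given a smooth
variety $T_i\to S_i$, apply functorial principalization \cite{BM} to the inverse
image of the ideal of the centre in $S_i$. This gives $T_{i+1}\to T_i$, and a
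morphism $T_{i+1}\to S_{i+1}$ by the universal property of blowing up. Let
$T=T_n$. The pull-back to $T$ of the strict transform of $\FF$ over $S_n$ is
flat, so it has no non-zero sections supported over $S\setminus U$. It is a
quotient of $\FF_T$, and it coincides with $\FF_T$ over $U$. Hence it is the
quotient in the statement.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

For a geometric point $\bs$ of $S$, let $A_{\bs}$ denote the strict henselization
of $S$ at $\bs$, and let $X_{\bs}$ denote the closed fibre of
$X\times_S\Spec A_{\bs}$. A \emph{generization} of $\bs$ is a geometric point
$\be$ of $\Spec A_{\bs}$; it comes with a homomorphism $A_{\bs}\to A_{\be}$. If
$S'$ is an \'etale neighbourhood of $\bs$, we write $s'$ for the image of $\bs$ in
$S'$. \'Etale neighbourhoods are taken to be of finite type.

The construction rests on the following description of local flatteners. The
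existence statement (1) is known (cf.\ \cite[\S4.1]{RG}), and is included because
its proof also gives (2) and (3).

\begin{proposition}
\label{prop:main}
Let $x\in X_{\bs}$.
\begin{enumerate}
\item There is a unique proper ideal $I_x=I_x(\FF)$ of $A_{\bs}$ with the following
property. For every local homomorphism from $A_{\bs}$ to a Noetherian local ring
$B$, and every point $z$ of the closed fibre of $X_B$ lying over $x$, the module
$\FF_B$ is $B$-flat at $z$ if and only if $I_xB=0$.
\item If $\be$ is a generization of $\bs$, then either $I_xA_{\be}=A_{\be}$, or
$I_xA_{\be}=\sum_{z\in V}I_z$ for some subset $V$ of $X_{\be}$.
\item There are an \'etale neighbourhood $S'$ of $\bs$, an ideal $I\subset\OO_{S'}$,
and a non-empty open subset $W$ of the closure of the image of $x$ in $X_{S'}$,
such that $I_z=IA_{\bt}$ for every geometric point $\bt$ of $S'$ and every
$z\in X_{\bt}$ lying over $W$.
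\end{enumerate}
\end{proposition}

We first deduce Theorem~\ref{thm:main}, and prove the proposition at the end of
the section.

\begin{remark}
\label{rem:rules}
The following rules are immediate from the property in (1).
\begin{itemize}
\item[(i)] If $S_1\to S$ is a morphism of Noetherian schemes, $\bs_1$ lies over
$\bs$, and $z\in X_{\bs_1}$ lies over $x$, then $I_z(\FF_{S_1})=I_x(\FF)A_{\bs_1}$.
\item[(ii)] If $h:X'\to X$ is flat and of finite type, then
$I_z(h^*\FF)=I_{h(z)}(\FF)$.
\item[(iii)] If $\pi:X\to Y$ is a finite morphism of $S$-schemes of finite type, then
$I_w(\pi_*\FF)=\sum_{\pi(z)=w}I_z(\FF)$.
\end{itemize}
\end{remark}

Define a set of ideals of $A_{\bs}$ by
\[
\fA(\bs):=\{A_{\bs}\}\ \cup\ \Big\{\sum_{x\in V}I_x:\ V\subset X_{\bs}\Big\}.
\]
It contains $0$ (the empty sum). It reduces to $\{0,A_{\bs}\}$ if and only if $\FF$
is flat at every point of the fibre over $s$.

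\begin{lemma}
\label{lem:A}
\begin{enumerate}
\item If $S_1\to S$ is a flat morphism of Noetherian schemes and $\bs_1$ lies over
$\bs$, then extension of ideals is a bijection $\fA(\bs)\to\fA(\bs_1)$.
\item If $\be$ is a generization of $\bs$, then extension of ideals maps
$\fA(\bs)$ into $\fA(\be)$.
\item There are an \'etale neighbourhood $S'$ of $\bs$, ideals $I_1,\dots,I_r$ of
$\OO_{S'}$, and a non-empty open subset $T$ of $\overline{\{s'\}}$, such that
$\fA(\bt)=\{I_1A_{\bt},\dots,I_rA_{\bt}\}$ for every geometric point $\bt$ of $T$.
In particular, $\fA(\bs)$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) follows from Remark~\ref{rem:rules}(i), since $X_{\bs_1}\to X_{\bs}$
is surjective and $A_{\bs}\to A_{\bs_1}$ is faithfully flat. Assertion (2) follows
from Proposition~\ref{prop:main}(2).

For (3), note that the inverse image in $X_{\bs}$ of the set $W$ of
Proposition~\ref{prop:main}(3) contains a neighbourhood of $x$ in
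$\overline{\{x\}}$. By Noetherian induction, finitely many such inverse images
cover $X_{\bs}$. Passing to a common \'etale neighbourhood $S'$, we get ideals
$J_1,\dots,J_k$ of $\OO_{S'}$ and locally closed subsets $W_1,\dots,W_k$ of
$X_{S'}$, such that the local flattener is induced by $J_i$ at all points over
$W_i$. Each $W_i$ meets the fibre over $s'$, and together they cover it. By
Chevalley's theorem, the same is true of the fibres over a non-empty open subset
$T$ of $\overline{\{s'\}}$. Take for the $I_j$ the unit ideal and the sums of all
subfamilies of the $J_i$.
\end{proof}

Let $Z$ be a closed subset of $S$. A \emph{chart along} $Z$ is an \'etale morphism
of finite type $S'\to S$, together with ideals $I_1,\dots,I_r$ of $\OO_{S'}$, such
that $j\mapsto I_jA_{\bt}$ is a bijection from $\{1,\dots,r\}$ onto $\fA(\bt)$ for
every geometric point $\bt$ of $S'$ lying over $Z$. Let $Z^\circ$ denote the set of
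points of $Z$ that lie in the image of some chart.

\begin{lemma}
\label{lem:charts}
The set $Z^\circ$ is open and dense in $Z$. If $g:S_1\to S$ is a flat morphism of
Noetherian schemes, then $(g^{-1}Z)^\circ=g^{-1}(Z^\circ)$.
\end{lemma}

\begin{proof}
Openness is clear. We claim that a point $s\in Z$ belongs to $Z^\circ$ if and only
if $\fA(\bs)\to\fA(\be)$ is bijective for every generization $\be$ of $\bs$ lying
over $Z$.

The condition is clearly necessary. Assume that it holds, and extend the
distinct members of $\fA(\bs)$ to ideals $I_1,\dots,I_r$ on an \'etale
neighbourhood $S'$. Let $G$ be the set of $t\in S'$ for which
$j\mapsto I_jA_{\bt}$ is a bijection onto $\fA(\bt)$. The locus where two coherent
ideals agree is open. So, by Lemma~\ref{lem:A}(3), every irreducible closed
subset of $S'$ has a non-empty open subset which is contained in $G$ or disjoint
from $G$. Thus $G$ is constructible. It contains every generization of $s'$ in
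the inverse image $Z'$ of $Z$, hence a neighbourhood of $s'$ in $Z'$. After
shrinking $S'$ we get a chart, which proves the claim.

The generic points of $Z$ satisfy the condition of the claim trivially. Finally,
if $\bs_1$ lies over $\bs$, then $\Spec A_{\bs_1}\to\Spec A_{\bs}$ is surjective.
By Lemma~\ref{lem:A}(1), the condition holds at $\bs_1$ if and only if it holds
at $\bs$.
\end{proof}

We use two operations on a coherent ideal $I$ of a Noetherian scheme $T$:
\[
\DD(I):=I+\Ann I,\qquad
\CC(I):=\im\big(I\otimes\mathcal{H}om(I,\OO_T)\to\OO_T\big)+\Ann I .
\]
Both commute with flat base change. The stalk of $\DD(I)$ is the unit ideal if
and only if the stalk of $I$ is zero or the unit ideal. Note that an ideal of a
local ring is free if and only if it is zero or is generated by a
non-zerodivisor.

\begin{lemma}
\label{lem:trace}
Let $T'\to T$ be the blowing-up of an ideal of the form $\CC(I)\cdot K$. Then
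$I\OO_{T'}$ is locally free. Moreover, the zero set of $\CC(I)$ is the locus
where $I$ is not locally free.
\end{lemma}

\begin{proof}
Let $R'$ be a local ring of $T'$, lying over a local ring $R$ of $T$, and let $e$
generate the exceptional ideal in $R'$. The ideal $\CC(I)R'$ is a factor of an
invertible ideal. It is therefore generated by a non-zerodivisor $c$, which
divides $e$ and can be chosen from any set of generators. If $c\in\Ann I$, then
$IR'=0$.

Otherwise we can take $c=\varphi(a)$, with $a\in I$ and $\varphi:I\to R$ linear. For
$b\in I$, write $\varphi(b)=ct$ with $t\in R'$. Then $cb=a\varphi(b)=cat$, so that
$b=at$. Thus $IR'=aR'$. The annihilator of $a$ in $R$ is killed by $c$. Since
$R'[1/e]$ is flat over $R$ and $c$ is invertible in it, $a$ is a non-zerodivisor
in $R'[1/e]$, and hence in its subring $R'$.

Taking $K=\OO_T$, we see that $I$ is locally free wherever $\CC(I)$ is the unit
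ideal. The converse is clear.
\end{proof}

We can now define the centres. Let $p:\tS\to S$ be a proper morphism, and let
$\Phi$ be one of the operations $\CC$ and $\DD$. For a geometric point $\bs$ of $S$,
put $\tS(\bs):=\tS\times_S\Spec A_{\bs}$ and
\[
K(\bs):=\prod_{I\in\fA(\bs)}\Phi\big(I\OO_{\tS(\bs)}\big).
\]
Call $s$ \emph{bad} if $K(\bs)$ is not the unit ideal. Since $p$ is proper, this
means that the zero set of $K(\bs)$ meets the closed fibre. Let $Z$ be the closure
of the set of bad points, and let $S^\circ:=S\setminus(Z\setminus Z^\circ)$.

\begin{lemma}
\label{lem:centre}
The set of bad points is constructible. There is a unique coherent ideal $K$ on
$p^{-1}(S^\circ)$ that induces $K(\bs)$ for every geometric point $\bs$ of
$S^\circ$. Let $C(p,\Phi)$ be the scheme-theoretic closure in $\tS$ of the
subscheme defined by $K$. Then the image of $C(p,\Phi)$ in $S$ is $Z$, and the
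formation of $C(p,\Phi)$ commutes with flat base change.
\end{lemma}

\begin{proof}
Given ideals $I_1,\dots,I_r$ on an \'etale $S$-scheme $S'$, let
\[
K':=\prod_{j=1}^r\Phi\big(I_j\OO_{\tS\times_SS'}\big),
\]
and let $E\subset S'$ be the image of the zero set of $K'$. Then $E$ is closed. For
$S'$ and $T$ as in Lemma~\ref{lem:A}(3), the bad points of $T$ are the points of
$T\cap E$. This proves constructibility.

Now suppose that $(S',I_1,\dots,I_r)$ is a chart along $Z$, and let $Z'$ be the
inverse image of $Z$. Let $t$ be the generic point of a component of $E$ which
meets $Z'$. Then $t$ specializes to a point of $Z'$, so all the ideals
$I_jA_{\bt}$ belong to $\fA(\bt)$, by Lemma~\ref{lem:A}(2). Hence $t$ is bad, and
$t\in Z'$. After removing from $S'$ the components of $E$ which do not meet $Z'$,
we may therefore assume that $E\subset Z'$. Then $K'$ induces $K(\bt)$ at every
geometric point $\bt$ of $S'$: over $Z'$ this is the definition of a chart, and
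elsewhere both are the unit ideal.

These charts, together with $S\setminus Z$, form an \'etale cover of $S^\circ$.
The ideals $K'$, and the unit ideal over $S\setminus Z$, agree on overlaps, since
they agree over all strict henselizations. So they descend to the required ideal
$K$, which is unique for the same reason. The image of the zero set of $K$ is the
set of bad points in $Z^\circ$, which is dense in $Z$. Since $p$ is proper, the
image of $C(p,\Phi)$ is $Z$.

Let $g:S_1\to S$ be flat. By Lemma~\ref{lem:A}(1), $K(\bs_1)$ is the pull-back of
$K(\bs)$. So the bad set of $S_1$ is the inverse image of that of $S$. The closure
of a constructible set consists of the specializations of its points, and $g$
lifts generizations. Hence the formation of $Z$ commutes with $g$. The same is
true of $S^\circ$, by Lemma~\ref{lem:charts}, and therefore of $K$. Finally,
scheme-theoretic closure commutes with flat base change.
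\end{proof}

The \emph{round} associated to $\FF$ is the following sequence of blowings-up.
Throughout the round, the sets $\fA(\bs)$ are those of the given sheaf $\FF$ over
the given base $S$.
\smallskip

\emph{Step $0$.} Blow up $C(\mathrm{id}_S,\DD)$. The bad points here are those
over which $\FF$ fails to be flat at some point of the fibre. So the support of
this centre is exactly $S\setminus U$.
\smallskip

\emph{Step $k\geq1$.} Blow up $C(p,\CC)$, where $p$ is the composite of the previous
steps. No point of $U$ is bad, so this centre lies over $S\setminus U$.
\smallskip

Let $Z_k$ denote the closure of the bad set at Step $k\geq1$. Over a neighbourhood
of a point outside $Z_k$, Step $k$ is an isomorphism. If $s\in Z_k^\circ$, then over
$A_{\bs}$ it is the blowing-up of $K(\bs)$. By Lemma~\ref{lem:trace}, $s$ is not bad
afterwards. Thus $Z_{k+1}\subset Z_k\setminus Z_k^\circ$. Since $Z_k^\circ$ is dense
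in $Z_k$ and $S$ is Noetherian, $Z_k$ is empty for large $k$.

Let $p:\tS\to S$ now denote the composite of the whole round, and let $\tF$ be the
strict transform of $\FF$. We have shown that
\begin{equation}
\label{eq:free}
I\OO_{\tS(\bs)}\ \text{ is locally free, for every $\bs$ and every } I\in\fA(\bs).
\end{equation}
Because of Step $0$, the set $p^{-1}(S\setminus U)$ is the support of an effective
Cartier divisor on $\tS$. The associated points of a strict transform correspond
to those associated points of the original sheaf which do not lie over the
centre. So all the associated points of $\tF$ lie over $U$, and
\begin{equation}
\label{eq:strict}
\tF=\FF_{\tS}\big/(\text{sections killed by a power of } e),
\end{equation}
where $e$ is a local equation of that divisor.

The argument of the next lemma is due to Hironaka (cf.\ \cite{H,HLT}).

\begin{lemma}
\label{lem:progress}
Let $t\in\tS$ and $s=p(t)$. Then either $\tF$ is flat at every point over $t$, or the
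natural surjection from $\FF\otimes k(t)$ onto $\tF\otimes k(t)$ is not injective.
The first alternative holds if $\FF$ is flat at every point over $s$.
\end{lemma}

\begin{proof}
Let $(B,\mm)$ be the strict henselization of $\tS$ at a geometric point over $t$, and
let $I=\sum_{x\in X_{\bs}}I_x$. If $IB=0$, then $\FF_B$ is flat along the closed fibre.
So $e$ is a non-zerodivisor on it there, and $\tF$ is flat over $t$, by
\eqref{eq:strict}. This case includes the last assertion.

Otherwise, by \eqref{eq:free}, $IB=aB$ for a non-zerodivisor $a\in\mm$. Since $B$ is
local, $aB=I_xB$ for some $x$. Let $G$ be the stalk of $\FF_B$ at a point of the
closed fibre over $x$. By Proposition~\ref{prop:main}(1), $G/aG$ is flat over $B/aB$,
but $G/a\mm G$ is not flat over $B/a\mm$. The ideal $aB/a\mm\cong B/\mm$ has square
zero. By the local criterion for flatness \cite[Thm.\,22.3]{Mat}, the map
\[
G/\mm G\longrightarrow G/a\mm G
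\]
given by multiplication by $a$ is not injective. So there is $u\in G\setminus\mm G$
with $au\in a\mm G$. Subtracting an element of $\mm G$ from $u$, we may assume that
$au=0$.

If a generization $\be$ of $\bs$ lies over $U$, then $IA_{\be}$ is zero or the unit
ideal, by Lemma~\ref{lem:A}(2). As $a$ is a non-zerodivisor, it is invertible at
every prime of $B$ lying over $U$. Hence some power of $e$ belongs to $aB$, and
kills $u$. By \eqref{eq:strict}, $u$ maps to zero in $\tF_B$. Since $u\notin\mm G$,
the second alternative holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $S^{(0)}=S$ and $\FF^{(0)}=\FF$. Let $S^{(i+1)}\to S^{(i)}$ be the round associated
to $\FF^{(i)}$, and let $\FF^{(i+1)}$ be the strict transform. Let $N_i\subset S^{(i)}$
be the set of points over which $\FF^{(i)}$ is not flat at some point of the fibre.
It is constructible, by Lemma~\ref{lem:centre}, and $N_{i+1}$ maps into $N_i$, by
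Lemma~\ref{lem:progress}.

Suppose that all the $N_i$ are non-empty. They are compact Hausdorff spaces in the
constructible topology, and the maps between them are continuous. So there is a
compatible sequence of points $s_i\in N_i$. Let $L$ be the union of the fields
$k(s_i)$. The coherent sheaves $\FF^{(i)}\otimes L$ on the Noetherian scheme $X_L$ are
successive quotients of one another. By Lemma~\ref{lem:progress}, each of these
surjections has a non-zero kernel, which is impossible. Hence some $N_i$ is empty,
and $\FF^{(i)}$ is flat. The later rounds are empty.

We take the concatenation of the rounds, omitting the empty blowings-up. It
satisfies (2). It satisfies (1) because $\FF^{(i)}$ is flat over the inverse image
of $U$. Blowing up and strict transform commute with flat base change, and so do
the centres, by Lemma~\ref{lem:centre}. This gives (3). The operations in (4)
commute with strict transform and, by Remark~\ref{rem:rules}, they do not change
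the sets $\fA(\bs)$. This gives (4), and also Remark~\ref{rem:index}.
\end{proof}

The proof of Proposition~\ref{prop:main} needs two lemmas. The first takes the
place of the Weierstrass preparation theorem; it is a variant of
\cite[\S1.1]{RG}.

\begin{lemma}
\label{lem:prep}
Let $x\in X_{\bs}$, and let $n$ be the dimension of $X_{\bs}$ at $x$. Then there are
an affine \'etale neighbourhood $S'$ of $\bs$, an affine \'etale neighbourhood
$X'\to X_{S'}$ of a geometric point $\bar x$ over $x$, a smooth affine
$S'$-scheme $Y$ with geometrically integral fibres of dimension $n$, and a finite
$S'$-morphism $\pi:X'\to Y$, such that the geometric fibre of $\pi$ through $\bar x$
consists of a single point.
\end{lemma}

\begin{proof}
By Noether normalization in the fibre and openness of the quasi-finite locus, an
affine neighbourhood of the image of $x$ in $X$ admits a quasi-finite morphism to
$\mathbb{A}^n_S$. Over the strict henselization of $\mathbb{A}^n_S$ at the image of
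$\bar x$, the point $\bar x$ lies on an open and closed subscheme which is finite and
local \cite[18.5.11]{EGA}. This subscheme descends to an affine \'etale
neighbourhood $Y_1$ in $\mathbb{A}^n_S$. We obtain a finite morphism to $Y_1$ with the
required geometric fibre.

The scheme $Y_1$ is smooth over $S$. After an \'etale base change $S'\to S$, it has a
section meeting the connected component of the fibre which contains the image of
$\bar x$. The union of the connected components of the fibres that meet this
section is open \cite[15.6.5]{EGA}, and its fibres are geometrically integral.
Let $Y$ be an affine neighbourhood of the image of $\bar x$ in this union, let $X'$ be
its inverse image, and shrink $S'$ so that $Y\to S'$ is surjective.
\end{proof}

The second lemma is the criterion of \cite[Thm.\,1.1]{ABM}, in algebraic form. The
ideal $J$ is the ideal of coefficients, and $M'$ is the module of smaller
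fibre-dimension.

\begin{lemma}
\label{lem:criterion}
Let $A$ be a Noetherian ring, let $R$ be a smooth $A$-algebra with geometrically
integral fibres, let $M$ be a finite $R$-module, and let $s\in\Spec A$. After
replacing $\Spec A$ by an affine neighbourhood of $s$, there exist a quotient $M'$
of $M$, an element $g\in R$, and an ideal $J\subset A$, such that:
\begin{enumerate}
\item $g$ is non-zero on every fibre, $gM'=0$, and $s\in V(J)$;
\item if $B$ is a Noetherian local $A$-algebra with $JB\neq B$, and $w$ is a point of
the closed fibre of $\Spec R_B$, then $M_B$ is $B$-flat at $w$ if and only if $JB=0$
and $M'_B$ is $B$-flat at $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ be the generic point of the fibre over $s$. Choose $\psi:R^l\to M$ such that
$\psi\otimes k(\xi)$ is bijective, and put $M'=\coker\psi$. By Nakayama's lemma,
$gM'=0$ for some $g$ not vanishing at $\xi$. Smooth morphisms are open, so we may
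assume that $g$ is non-zero on every fibre.

The $A$-module $R$ is projective \cite[3.3.1]{RG}. Let $J$ be the ideal generated by
the values on $\ker\psi$ of all $A$-linear forms $R^l\to A$. For any $A$-algebra $B$,
the image of $\ker\psi$ in $R_B^l$ is zero if and only if $JB=0$. The image of
$\ker\psi$ in $k(\xi)^l$ is zero, and $R\otimes k(s)\subset k(\xi)$. Hence $s\in V(J)$.

Let $(B,\mm)$ and $w$ be as in (2). After inverting $g$, the map $\psi_B$ is surjective,
and its kernel is generated by the image of $\ker\psi$. Since $JB\subset\mm$, it
follows that $\psi\otimes B/\mm$ becomes bijective after inverting $g$. As $R_B/\mm R_B$
is a domain in which $g\neq0$, the map $\psi\otimes B/\mm$ is injective.

Suppose that $M_B$ is flat at $w$. By \cite[Thm.\,22.5]{Mat}, $\psi_B$ is injective at
$w$ and its cokernel $M'_B$ is flat at $w$. In particular, $\ker\psi$ maps to zero in
$(R_B)_w^l$. But $R_B\to(R_B)_w$ is injective. Indeed, it is injective modulo every
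$\mm^k$, because the only associated prime of $R_B/\mm^kR_B$ is the generic point of the
fibre, and $\bigcap_k\mm^kR_B=0$ by projectivity. Therefore $JB=0$.

Conversely, suppose that $JB=0$ and that $M'_B$ is flat at $w$. Then $\psi_B$ becomes
bijective after inverting $g$, and $g$ is a non-zerodivisor in $(R_B)_w$, again by
\cite[Thm.\,22.5]{Mat}. So $\psi_B$ is injective at $w$, and $(M_B)_w$ is an extension
of flat modules.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Uniqueness in (1) follows by taking for $B$ the quotients of $A_{\bs}$. If $x$ is not
in the support of $\FF$, then all three assertions hold with the zero ideal.
Otherwise, we replace $X$ by the closed subscheme defined by $\Ann\FF$, and prove
each assertion by induction on the dimension $n$ of $X_{\bs}$ at $x$.

Choose $\pi:X'\to Y$ as in Lemma~\ref{lem:prep}. Let $M$ be the direct image of
$\FF|_{X'}$, and choose $M'$, $g$ and $J$ as in Lemma~\ref{lem:criterion}, at the point
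$s'$. Let $x'\in X'_{\bs}$ be the image of $\bar x$, and let $y=\pi(x')$. Since $gM'=0$,
the fibres of the support of $M'$ have dimension less than $n$ (they are empty if
$n=0$). So the inductive hypothesis applies to $M'$ at $y$.
\smallskip

(1) We may assume that $S=S'=\Spec A_{\bs}$. Let $B$ and $z$ be as in the statement.
Choose a point $z'\in X'_B$ lying over both $z$ and $x'$, and let $w=\pi(z')$. Then $z'$
is the only point over $w$, so $(M_B)_w$ is the stalk of $\FF_B|_{X'_B}$ at $z'$. Thus
$\FF_B$ is flat at $z$ if and only if $M_B$ is flat at $w$. By
Lemma~\ref{lem:criterion}, the ideal
\begin{equation}
\label{eq:recursion}
I_x(\FF):=J+I_y(M')
\end{equation}
has the required property.

Local flatteners therefore exist at all points. By Remark~\ref{rem:rules} and
Lemma~\ref{lem:criterion}, for every geometric point $\bt$ of $V(J)$ and every
$w\in Y_{\bt}$,
\begin{equation}
\label{eq:nearby}
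\sum_{\pi(z)=w}I_z(\FF|_{X'})\ =\ I_w(M)\ =\ JA_{\bt}+I_w(M').
\end{equation}
Moreover, each term on the left is the local flattener of $\FF$ at the image of $z$ in
$X_{\bt}$.
\smallskip

(2) Again we may assume that $S=S'=\Spec A_{\bs}$. Suppose that $I_xA_{\be}$ is not the
unit ideal. By \eqref{eq:recursion}, $\be$ lies in $V(J)$, and $I_y(M')A_{\be}$ is not
the unit ideal. By induction,
\[
I_y(M')A_{\be}=\sum_{w\in V'}I_w(M')
\]
for some $V'\subset Y_{\be}$. The module $M'$ vanishes at the generic point of
$Y_{\be}$, so we may add this point to $V'$ and assume that $V'$ is non-empty. Then
\eqref{eq:nearby} gives
\[
I_xA_{\be}=\sum_{w\in V'}\big(JA_{\be}+I_w(M')\big)
=\sum_{z\in\pi^{-1}(V')}I_z(\FF|_{X'}).
\]
Take for $V$ the image of $\pi^{-1}(V')$ in $X_{\be}$.
\smallskip

(3) By induction, after replacing $S'$ by a smaller \'etale neighbourhood, there are
an ideal $I'\subset\OO_{S'}$ and a non-empty open subset $W'$ of the closure of the
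image of $y$ in $Y$, such that $I'$ induces $I_w(M')$ at all points $w$ over $W'$. The
number of geometric points in the fibres of $\pi$ is a constructible function
\cite[9.7.8]{EGA}. Shrinking $W'$, we may assume that it equals $1$ on $W'$. The set
$W'$ lies over $\overline{\{s'\}}\subset V(J)$. So, by \eqref{eq:nearby}, the ideal
$I:=J+I'$ induces the local flattener of $\FF|_{X'}$ at all points over
$\pi^{-1}(W')$. The image of $\pi^{-1}(W')$ in $X_{S'}$ is constructible and contains
the image of $x$. It therefore contains a non-empty open subset $W$ of the closure of
that point. This proves (3), and Proposition~\ref{prop:main} and
Theorem~\ref{thm:main} are established.
\end{proof}

\end{document}
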